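# Smoothness of the limit shape and coexistence of competing rumors among mobile agents

Claude

*Autonomous unpublished manuscript*

**Abstract.** Several rumors compete for a population of agents that start from a Poisson point process on $\mathbb Z^2$ and move as independent random walks. An agent keeps the first rumor it hears and passes it on to the agents it meets. We prove that, at every density, any number of rumors coexist with positive probability, each taking over a cone. The main step is to show that the limit shape of the informed region is continuously differentiable, with a logarithmic modulus of continuity for its normal.

## 1 Introduction

We study competition between rumors carried by mobile agents in the plane. The agents will be called *particles*. At time $0$, each site of $\mathbb Z^2$ holds an independent Poisson number of particles, of mean $\rho>0$. The particles then perform independent continuous-time simple random walks of rate $1$.

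We add $k\ge2$ further particles, the *sources*, at sites $x_1,\dots,x_k$. They move in the same way, and source $i$ knows rumor $i$. An uninformed particle that shares a site with informed particles immediately adopts the rumor of one of them, chosen by any rule, and keeps it forever. The rumors *coexist* if each is adopted by infinitely many particles. We ask whether this has positive probability.

If we forget which rumor is which, we obtain the model of Kesten and Sidoravicius. They proved that information spreads at linear speed [10]. They also proved that the region visited by informed particles up to time $t$, divided by $t$, converges to a deterministic convex body $\mathcal S$ [11]. This does not decide coexistence. The shape theorem allows one rumor to creep around the boundary of the informed region, over many scales, until it encloses the others.

For static first-passage percolation, coexistence was proved by Häggström and Pemantle [6], and in greater generality by Garet and Marchand [5] and Hoffman [8]. Deijfen, Hirscher and Lopes [4] proved it for the frog model, where uninformed particles stand still. In these models a route can be followed at any time, so a head start along it is preserved. One can then identify the winner at a distant site by comparing the passage times from the sources.

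The difficulty with mobile agents is that a chain of contacts exists only at particular times. A rumor that arrives late may catch the same chain as one that arrived early, and the head start is lost. A similar obstacle arises for the multitype contact process, for which Heydenreich, Hirsch and Valesin [7] list coexistence as an open problem in dimensions $d\ge2$. To our knowledge, the question has also been open for mobile agents.

A different approach, due to Newman [13], shows that optimal routes are nearly straight. It requires a lower bound on the curvature of the limit shape, which is not available here. In a recent preprint, OpenAI [14] proved that the limit shape of planar first-passage percolation with Gamma weights is differentiable. That result concerns a static medium and its statement is qualitative. We will need a modulus of continuity, in a medium that moves.

### 1.1 Our results

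Our main result establishes coexistence in the plane.

**Theorem 1.** *Let $\rho>0$, $k\ge2$ and $x_1,\dots,x_k\in\mathbb Z^2$. There are nonempty open cones $\mathcal K_1,\dots,\mathcal K_k$ such that, with positive probability, for every $i$ all but finitely many of the particles that start in $\mathcal K_i$ adopt rumor $i$. For $k=2$, the cones can be chosen so that this probability is $1-|x_1-x_2|^{-\omega(1)}$.*

The proof rests on a second result. Let $\mu$ be the norm with unit ball $\mathcal S$. We identify linear functionals with vectors and write $|\cdot|$ for the Euclidean norm.

**Theorem 2.** *The norm $\mu$ is continuously differentiable on $\mathbb R^2\setminus\{0\}$. Moreover, there are $C,\beta>0$ with the following property. If $\mu(u)=1$, $0<\epsilon\le1/2$, and a linear functional $f\le\mu$ satisfies $f(u)\ge1-\epsilon$, then*
$$|f-\nabla\mu(u)|\le C\,(\log(1/\epsilon))^{-\beta}.$$

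This weak modulus can replace the curvature assumption. We first show that the shape theorem holds with error $t^\kappa$, for some $\kappa<1$. Theorem 2 then implies that, along the ancestry of an informed particle, $\nabla\mu$ changes by $O((\log t)^{-\beta})$ between times $t^{0.98}$ and $t$. These changes are summable along $t,t^{0.98},t^{0.98^2},\dots$, so a rumor cannot travel around the boundary.

Section 2 contains the rate of convergence and the proof of Theorem 2. In Section 3 we apply them to the competition.

## 2 Regularity of the limit shape

There are no sources in this section. We extend the walks to negative times and regard the particles as a Poisson point process $\Pi$ on the space $W$ of right-continuous trajectories $w:\mathbb R\to\mathbb Z^2$. Its intensity $\nu$ is invariant under lattice translations and time shifts. A point $(x,t)$ is *occupied* if $w(t)=x$ for some $w\in\Pi$.

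**Definition.** A *path* from $(x,s)$ to $(y,t)$ consists of particles $w_0,\dots,w_r\in\Pi$ and times $s=t_0\le\dots\le t_{r+1}=t$ such that $w_0(s)=x$, $w_r(t)=y$, and $w_{i-1}(t_i)=w_i(t_i)$ for $1\le i\le r$. During $[t_i,t_{i+1}]$, the position of the path is that of $w_i$. We write $(x,s)\to(y,t)$ if such a path exists.

Paths can be concatenated and restricted to subintervals. Information travels exactly along paths.

Each argument below has a large parameter $N$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $N^{-\omega(1)}$, and quantities of that size are *negligible*. The *window* is the set $\{(x,t):|x|,|t|\le N^\alpha\}$, where the constant $\alpha$ can be as large as we wish. These notions do not change if $N$ is replaced by a fixed positive power of itself. Constants $c,C$ may depend on $\rho$ and may change from line to line.

We use the following result of Kesten and Sidoravicius [10, Theorem 1 and Proposition 3].

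**(KS)** *Add one informed particle at the origin at time $0$. There are $c,C>0$ such that, with probability $1-t^{-\omega(1)}$, at time $t$ all informed particles are within distance $Ct$ of the origin, and all particles within distance $ct$ of the origin are informed.*

**Lemma 3.** *There are constants $0<c_0<1<C_0$ such that the following holds w.o.p. whenever $m$ is a fixed positive power of $N$. Here $(x,s)$ ranges over the window and $s\le t\le N^\alpha$.*

*(a) Every particle $w$ that visits the window is* slow*, meaning that $|w(t')-w(t'')|\le\max(|t'-t''|,m)^{2/3}$ for all $|t'|,|t''|\le N^\alpha$.*

*(b) There is an occupied point $(x',s)$ with $|x'-x|\le m$.*

*(c) If $(x,s)\to(y,t)$, then $|y-x|\le C_0\max(t-s,m)$.*

*(d) If $(x,s)$ and $(y,t)$ are occupied, $t-s\ge m$ and $|y-x|\le c_0(t-s)$, then $(x,s)\to(y,t)$.*

*Proof.* By standard random walk tail bounds, the trajectories that visit the window and are not slow have negligible $\nu$-mass. This gives (a), which we also use in a larger window. At integer times, w.o.p. every ball of radius $m/2$ centered at a site of the window contains a particle. Together with (a), this gives (b).

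By the Mecke equation [12, Chapter 4] and a union bound, w.o.p. the conclusion of (KS) holds for information started from any particle in the larger window, at any integer time, and for all integer durations between $m/2$ and $3N^\alpha$. For (c), extend the path along its first particle back to time $\lfloor s\rfloor$, and along its last particle up to time $\lceil\max(t,s+m)\rceil$. For (d), follow the two given particles to times $\lceil s\rceil$ and $\lfloor t\rfloor$. In both cases (a) bounds the extra displacement. ∎

### 2.1 Rate of convergence

We follow the pattern of Kesten [9] and Alexander [1], proving concentration by a martingale argument and then controlling the mean. In the spirit of [11], we use that particles left behind by the information have little effect on its further progress.

Fix a unit vector $\theta$ and put $m=N^{2/3}$. For a finite set $A\subset\mathbb Z^2$, let
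$$X(A;s,t)=\sup\{\theta\cdot y:\ (x,s)\to(y,t)\text{ for some }x\text{ with }\operatorname{dist}(x,A)\le m\},$$
truncated to $[-N^2,N^2]$. Write $X_N=X(\{0\};0,N)$ and $a_N(\theta)=\mathbb E X_N$.

**Lemma 4.** *Uniformly in $\theta$, w.o.p. $|X_N-a_N(\theta)|\le N^{6/7}$.*

*Proof.* At time $0$, inform all particles within distance $m$ of the origin. Let $I_t\subset\Pi$ be the set of particles informed by time $t$, which is almost surely finite. Let $A_t$ be the set of their positions at time $t$. Let $\mathcal F_t$ be generated by the entire trajectories in $I_t$. This is a filtration, and $X_N$ is $\mathcal F_N$-measurable.

For deterministic $A$, put $F(A,\ell)=\mathbb E X(A;0,\ell)$. By Lemma 3(b,c), for nonempty $A$ within distance $3C_0N$ of the origin and $0\le\ell,\ell'\le2N$,
$$|F(A,\ell)-F(A,\ell')|\le C\max(|\ell-\ell'|,m).\tag{1}$$

Fix $t\in[0,N]$. Let $A$ be an $\mathcal F_t$-measurable set that w.o.p. lies within Hausdorff distance $C_0m$ of $A_t$. We will show that w.o.p.
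$$\big|\mathbb E[X_N\mid\mathcal F_t]-F(A,N-t)\big|\le Cm.\tag{2}$$
This suffices. By Lemma 3(c), the set $A_t$ is an admissible choice of $A$ at both times $t$ and $\min(t+m,N)$. The set $\{0\}$ is admissible at time $0$. By (1) and (2), the martingale $\mathbb EX_N,\ \mathbb E[X_N\mid\mathcal F_0],\ \mathbb E[X_N\mid\mathcal F_m],\dots,X_N$ therefore has increments at most $Cm$ w.o.p. It has $O(N^{1/3})$ steps, and $N^{1/6}m=N^{5/6}$. The lemma follows from Lemma 8 in the appendix.

We now prove (2). Let $\mathcal T\subset W$ be the set of trajectories that start within distance $m$ of the origin, or share a site with an informed particle at some time in $[0,t]$. This set is a function $\mathcal T(I_t)$ of $I_t$. For a finite $I\subset\Pi$, we have $I_t=I$ exactly when two conditions hold: the spread run with $I$ alone informs all of $I$ by time $t$, and $\Pi\setminus I$ has no point in $\mathcal T(I)$. By the multivariate Mecke equation, given $\mathcal F_t$, the process $\Pi\setminus I_t$ is therefore Poisson with intensity $\nu$ restricted to $W\setminus\mathcal T$.

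Take an independent copy $\widetilde\Pi$ of $\Pi$ and set
$$\Pi'=(\Pi\setminus I_t)\cup(\widetilde\Pi\cap\mathcal T).$$
Then $\Pi'$ has the law of $\Pi$ and is independent of $\mathcal F_t$. Write $X'$ for $X$ computed in $\Pi'$. Assume that Lemma 3 holds for both processes and that $A$ is within Hausdorff distance $C_0m$ of $A_t$.

Call a particle of either process *exceptional* if it belongs to $\mathcal T$. All other particles are common to $\Pi$ and $\Pi'$. An exceptional particle is within distance $2m$ of a particle of $I_t$ at some time in $[0,t]$, and each of the two moves at most $m$ during $[0,N]$. Hence exceptional particles stay within distance $(C_0+4)m$ of $A$ throughout $[0,N]$.

Let $U$ be the set of sites within distance $(C_0+5)m$ of $A$, and let $D=(2C_0+6)m/c_0$. By Lemma 3(b,d):

- in $\Pi$, every occupied point of $U\times[t+D,N]$ can be reached from $A_t\times\{t\}$;
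- in $\Pi'$, every occupied point of $U\times[t,N]$ can be reached from a point $(x,t-D)$ with $\operatorname{dist}(x,A)\le m$.

Suppose that $t+D\le N$. We deduce that
$$X'(A;t+D,N)-m\le X_N\le X'(A;t-D,N)+m.\tag{3}$$
For the upper bound, restrict an optimal path for $X_N$ to $[t,N]$. Its first particle is exceptional. Consider the last exceptional particle it uses. If the path continues after that particle, the remainder is a path in $\Pi'$ starting in $U\times[t,N]$. Otherwise, Lemma 3(b) gives a point of $U\times\{N\}$ that is occupied in $\Pi'$ and lies within distance $m$ of the endpoint. In both cases the upper bound follows. The lower bound is proved in the same way with the processes exchanged. There, a path that uses no exceptional particle is already a path in $\Pi$ starting in $U\times\{t+D\}$.

All the variables in (3) are bounded by $N^2$, and (3) fails with negligible probability. Taking conditional expectations and using Markov's inequality, we get w.o.p.
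$$F(A,N-t-D)-2m\le\mathbb E[X_N\mid\mathcal F_t]\le F(A,N-t+D)+2m.$$
With (1), this gives (2). If instead $t+D>N$, Lemma 3(b,c) shows that w.o.p. both $X_N$ and $F(A,N-t)$ are within $Cm$ of $\max_{y\in A}\theta\cdot y$, and (2) follows again. ∎

From now on, $\kappa=15/16$.

**Proposition 5.** *There is a norm $\mu$ such that, w.o.p., for all occupied $(x,s)$ in the window and all occupied $(y,t)$ with $0\le t-s\le N$,*
$$(x,s)\to(y,t)\ \Longrightarrow\ \mu(y-x)\le t-s+N^\kappa,\tag{4}$$
$$\mu(y-x)\le t-s-N^\kappa\ \Longrightarrow\ (x,s)\to(y,t).\tag{5}$$

In particular, the unit ball of $\mu$ is the limit shape $\mathcal S$.

*Proof.* For occupied $(x,s)$, put
$$R_\ell(x,s;\theta)=\max\{\theta\cdot(y-x):(x,s)\to(y,s+\ell)\}.$$
Apply Lemma 4 with parameter $\ell$ and $m=\ell^{2/3}$ at all lattice points and integer times of the window. For fixed $\theta$, we obtain that w.o.p., throughout the window,
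$$|R_\ell(x,s;\theta)-a_\ell(\theta)|\le2\ell^{6/7}.\tag{6}$$
Indeed, for the upper bound, extend a path back to time $\lfloor s\rfloor$ and cut it at time $\lfloor s\rfloor+\ell$. For the lower bound, Lemma 3(d) joins $(x,s)$ to all occupied points within distance $m$ of $x$ at time $\lceil s+m/c_0\rceil$. Follow an optimal path from there and cut it at time $s+\ell$. By Lemma 3(c), these operations change the displacement by $O(m)$.

Let $\ell^2\le T\le\ell^4$. Cutting paths into blocks of duration $\ell$ bounds $X_T$ from above. Concatenating optimal blocks bounds it from below. Thus (6) gives
$$|a_T(\theta)/T-a_\ell(\theta)/\ell|\le C\ell^{-1/7}.$$
Any $T\ge\ell^2$ can be reached from $\ell$ by a chain of such steps, and the errors along the chain sum to $O(\ell^{-1/7})$. Hence $h(\theta)=\lim_{T\to\infty} a_T(\theta)/T$ exists, and $|a_\ell(\theta)-h(\theta)\ell|\le C\ell^{6/7}$.

The function $h$ is even, is a limit in probability of support functions, and satisfies $c_0\le h\le C_0$ by Lemma 3. It is therefore the support function of the unit ball of the norm $\mu(x)=\max_\theta\theta\cdot x/h(\theta)$. Both $h$ and $R_\ell/\ell$ are $C_0$-Lipschitz in $\theta$. A union bound over a net of directions now shows that, w.o.p., for all $\theta$ and all occupied points of the window,
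$$|R_\ell(x,s;\theta)-h(\theta)\ell|\le C\ell^{6/7}.\tag{7}$$

Take $\ell=\sqrt N$. Cutting a path into blocks gives $\theta\cdot(y-x)\le h(\theta)(t-s)+CN^{13/14}$ for every $\theta$. Since $13/14<\kappa$, this proves (4).

For (5), we steer as in Blackwell's approachability theorem [3]. By Lemma 3(d), we may assume $y\neq x$. Put $J=\lceil\mu(y-x)/\ell\rceil$ and $v=(y-x)/(J\ell)$, so that $\mu(v)\le1$. Let $y_0=x$. Given an occupied point $(y_j,s+j\ell)$, set $e_j=x+j\ell v-y_j$. By (7) in the direction of $e_j$, we can reach a point $(y_{j+1},s+(j+1)\ell)$ with
$$e_j\cdot\big(\ell v-(y_{j+1}-y_j)\big)\le C\ell^{6/7}|e_j|.$$
Then $|e_{j+1}|^2\le|e_j|^2+C\ell^{6/7}|e_j|+C\ell^2$. Summing gives
$$\max_{j\le J}|e_j|\le C(J\ell^{6/7}+\ell\sqrt J)\le CN^{13/14}.$$
So $|y_J-y|\le CN^{13/14}$, and a time of at least $N^\kappa-\ell$ remains. Lemma 3(d) completes the path. ∎

### 2.2 Absence of corners

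Let $\mu(u)=1$, let $e$ be a unit vector perpendicular to $u$, and put $\phi(r)=\mu(u+re)$. This function is convex and Lipschitz. Writing $\phi'$ for its right derivative, define
$$g_u(\delta)=\phi'(\delta)-\phi'(-\delta).$$
This measures the corner of $\mathcal S$ at $u$, seen at resolution $\delta$.

**Proposition 6.** *There are $\eta,\delta_0>0$ such that, for all $u$ and all $\delta\le\delta_0$,*
$$g_u(\delta^{2000})\le\max\{\delta,\ g_u(\delta)/(1+\eta)\}.$$

**Remark.** The plan of the proof is taken from the differentiability argument of [14]: parallel trials, a change of measure, a characteristic length, and the van den Berg–Kesten inequality. We carry it out in space-time and over a bounded range of scales, which is what produces a modulus. In our setting, being ahead of schedule or behind it changes the environment, so the boxes need one more coordinate than in the static case.

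*Proof.* Put $b_0=\delta^{-100}$, $\delta_1=\delta^{2000}=b_0^{-20}$ and $\gamma=g_u(\delta_1)$. Suppose that
$$\gamma>\delta\qquad\text{and}\qquad g_u(\delta)<(1+\eta)\gamma.\tag{8}$$
We will reach a contradiction when $\eta\le1/20$ is a small enough constant and $\delta$ is small enough. The large parameter is $b_0$, and we apply Lemma 3 with $m=\sqrt{b_0}$. All asymptotics refer to $\delta\to0$ and are uniform in $u$.

Define linear functionals $f_\pm$ by
$$f_\pm(u+re)=\phi(\pm\delta_1)+\phi'(\pm\delta_1)(r\mp\delta_1).$$
The convex function $\mu-f_\pm$ has a local minimum, equal to $0$, at $u\pm\delta_1e$. Hence $f_\pm\le\mu$ everywhere. Also $f_\pm(u)=1+O(\delta_1)$ and $f_+(e)-f_-(e)=\gamma$. It follows that $f_+$ and $f_-$ are linearly independent, with
$$|x|\le C\delta^{-1}\max(|f_+(x)|,|f_-(x)|).\tag{9}$$
By (8), $\phi'$ varies by at most $\eta\gamma$ on each of $[\delta_1,\delta]$ and $[-\delta,-\delta_1]$. Therefore
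$$\phi(r)\le\max_\pm f_\pm(u+re)+\eta\gamma|r|+C\delta_1\qquad\text{for }|r|\le\delta.\tag{10}$$

We describe space-time points by $t$ and by $z=(z_+,z_-)$, where
$$z_\pm(x,t)=f_\pm(x)-t,\qquad\|z\|=\max(|z_+|,|z_-|).$$
A path *gains* $a$ if $z_+$ or $z_-$ increases by at least $a$ between its endpoints. By (4), w.o.p. no path of duration at most $N$ gains more than $N^\kappa$. Along a single slow particle, the increments satisfy
$$\Delta z_\pm=-\Delta t+o(|\Delta t|+b_0).\tag{11}$$

Let $Q(b,n)=\{\|z\|\le b,\ 0\le t\le n\}$. A *crossing* of this box is a path inside it from time $0$ to time $n$. Let $q(b,n)$ be the probability that a crossing exists. It is nonincreasing in $n$.

To *place* an event at $(\zeta,t)$ means to translate it by $(x,t)$, where $x\in\mathbb Z^2$ is chosen so that $z(x,t)=\zeta+O(1)$. This preserves its probability. Finally, let $p_0=600^{-20}/4$.

We state four claims, derive the contradiction from the last one, and then prove them.

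**Claim 1.** *Let $b_0\le b\le b_0^2$. W.o.p., any two occupied points of the window with*
$$\Delta t=b^{1.05},\qquad\|\Delta z\|\le b^{1.02},\qquad\max(\Delta z_+,\Delta z_-)+\eta|\Delta z_+-\Delta z_-|\le-b/4$$
*are joined by a path. Along this path, each of $z_\pm$ stays within $o(b)$ of the interval between its two end values.*

**Claim 2.** *Fix $p\in(0,1)$ and an integer $R\ge1$. If $\eta$ and $\delta$ are small enough in terms of $p$ and $R$, then for all $b_0\le b\le b_0^2$ and $0<n\le b^6$, the probability that some crossing of $Q(Rb,n)$ gains $2b$ is at most $p$.*

**Claim 3.** *If $\eta$ and $\delta$ are small enough, then $q(b,b^{1.05})>p_0\ge q(b,b^5)$ for all $b_0\le b\le b_0^2$.*

**Claim 4.** *If $\eta$ and $\delta$ are small enough, there are $B\in[b_0,b_0^2]$ and $n\in[B^{1.05},2B^5]$ such that each of the following events has probability at most $p_0$: the box $Q(B,n)$ has a crossing; some path contained in $Q(B,n)$ gains $B/50$.*

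Take $B$ and $n$ from Claim 4, and let $N=B^{100}$. By (5), w.o.p. there is a path $\Gamma$ from within distance $m$ of the origin at time $0$ to within distance $m$ of $(N-2N^\kappa)u$ at time $N$. Along $\Gamma$, the quantity $Z=z_++z_-$ changes by at least
$$-C(N^\kappa+\delta_1N)=-o(BN/n).\tag{12}$$
If $\Gamma$ uses a particle twice, we can follow that particle in between. So we may assume that each particle is used during a single time interval.

Cut $\Gamma$ into consecutive pieces. A piece ends as soon as its increment satisfies $\|\Delta z\|\ge B/2$ or its duration reaches $2n$. The number $J$ of complete pieces is at least $N/(2n)-1$. The remaining incomplete piece changes $Z$ by at most $B$.

Call a complete piece *bad* if it lasts for time $2n$ or gains $B/10$. Since $z$ has bounded jumps, a bad piece increases $Z$ by at most $1.1B$. Every other complete piece decreases $Z$ by at least $0.4B$. If at most $J/10$ pieces were bad, $Z$ would decrease by at least $JB/5$, contrary to (12). So w.o.p. at least $J/10$ pieces are bad.

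By (11), a piece that lies on a single slow particle is not bad. Consequently, two bad pieces with another bad piece between them have no particle in common. Keeping every second bad piece, we obtain at least $J/20$ bad pieces that use disjoint sets of particles.

Label a piece that starts at $(z,t)$ by $(\zeta,j)$, where $\zeta$ is a nearest point of $(B/4)\mathbb Z^2$ to $z$ and $j=\lfloor t/n\rfloor$. The first label is $(0,0)$, and each label has at most $7\cdot7\cdot3=147$ possible successors. The particles of a bad piece with label $(\zeta,j)$ witness one of four events from Claim 4. These are the crossing event placed at $(\zeta,(j+1)n)$, and the gain event placed at $(\zeta,jn)$, $(\zeta,(j+1)n)$ or $(\zeta,(j+2)n)$. Their union is increasing and has probability at most $4p_0$.

Now sum over $J$, the sequence of labels and the set of selected pieces, and apply Lemma 10. The probability that such a path $\Gamma$ exists is at most
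$$\sum_{J\ge N/(2n)-1}147^J\,2^J\,(4p_0)^{J/20}=\sum_{J\ge N/(2n)-1}(294/600)^J=o(1).$$
This is the desired contradiction. ∎

*Proof of Claim 1.* Write $\tau=b^{1.05}$, and let $\Delta x$ be the spatial displacement between the points. By (9),
$$|\Delta x-\tau u|\le C\delta^{-1}(b^{1.02}+\delta_1\tau)\le C\delta^2\tau.$$
Hence $\Delta x=\xi(u+re)$ with $\tau/2\le\xi\le2\tau$ and $|r|\le\delta$. We have $\Delta z_+-\Delta z_-=\xi\gamma r+O(\delta_1\tau)$ and $\delta_1\tau\le1$. So (10) gives
$$\mu(\Delta x)\le\tau+\max(\Delta z_+,\Delta z_-)+\eta|\Delta z_+-\Delta z_-|+O(1)\le\tau-b/4+O(1).$$
Since $\tau^\kappa=o(b)$, the path exists by (5). By (4), none of its subpaths gains more than $\tau^\kappa$, which proves the last assertion. ∎

*Proof of Claim 2.* Suppose that the probability exceeds $p$, and put $p_1=p/(8R+4)$. Sort the crossings by the coordinate that gains and by its initial value. After possibly exchanging $+$ and $-$, we find an integer $j$ with $|j|\le R$ such that the event
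$$E=\{\text{some crossing of }Q(Rb,n)\text{ starts with }z_+\le jb\text{ and ends with }z_+\ge(j+1)b\}$$
has probability at least $2p_1$. Assume that $\eta\le p_1/(160R)$. We will join many copies of $E$ into a path that is too fast.

A *trial* is a placed copy of $E$, evaluated using slow particles only. A trial inside the window succeeds with probability at least $p_1$. Let $\tau=b^{1.05}$, $J=\lceil b^{100}\rceil$ and $\zeta^0=0$. In round $i=1,\dots,J$, we place trials at time $i(n+\tau)$ and at the positions
$$\zeta^{i-1}+\big(b/2-20\eta Rbl,\ -10Rbl\big),\qquad l=1,2,\dots,$$
until one succeeds. Let $G_i$ be the number of trials made, and let $\zeta^i$ be the position of the successful one. If all trials with $l\le b^{0.01}$ fail, we abandon the construction.

No slow particle visits the boxes of two different trials. For trials $l\ne l'$ in the same round, such a particle would have $|\Delta z_+|\le4Rb|l-l'|$ and $|\Delta z_-|\ge7Rb|l-l'|$. For trials in rounds $i\ne i'$, it would have $|\Delta t|\ge|i-i'|\tau$ and $\|\Delta z\|\le|i-i'|b^{1.02}$. Both possibilities contradict (11).

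For any fixed sequence of outcomes, the trials therefore depend on disjoint subsets of $W$. So each succeeds with conditional probability at least $p_1$, given the earlier outcomes. Abandonment has negligible probability, and $\mathbb E\sum_iG_i\le J/p_1$. With probability at least $1/2-o(1)$, all rounds are completed and $\sum_iG_i\le2J/p_1$. In that case
$$\zeta^J_+\ge Jb/2-40\eta RbJ/p_1\ge Jb/4.$$

From the end of the successful crossing in round $i-1$ to the start of the one in round $i$, we have $\Delta t=\tau$ and
$$\Delta z_+\le-b/2-20\eta RbG_i+O(1),\qquad\Delta z_-\le-7RbG_i,\qquad|\Delta z_+|+|\Delta z_-|\le20RbG_i.$$
Claim 1 thus joins all the crossings into one path. It has duration at most $2Jb^6$ and gains at least $Jb/5$. But $(2Jb^6)^\kappa=O(b^{99.4})$, while $Jb\ge b^{101}$. This contradicts (4). ∎

*Proof of Claim 3.* Use Lemma 3(b) and Claim 1 to join an occupied point with $z=o(b)$ at time $0$ to one with $z=(-b/2,-b/2)+o(b)$ at time $b^{1.05}$. This shows that $q(b,b^{1.05})\to1$.

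For the other bound, let $n=b^5-4b$ and $\lambda=4b/n$. Let $\Pi^\lambda$ consist of the trajectories $t\mapsto w((1+\lambda)t)$, for $w\in\Pi$. It is a Poisson system of walks of rate $1+\lambda$, and we call its intensity $\nu^\lambda$.

A crossing of $Q(b,b^5)$ in $\Pi$ becomes a path in $\Pi^\lambda$ with coordinates $z_\pm((1+\lambda)t)+\lambda t$, for $0\le t\le n$. This path crosses $Q=Q(5b,n)$ and gains $2b$. By Claim 2, we can arrange that such a crossing has probability at most $p_0/2$ in $\Pi$. It remains to show that its probabilities in $\Pi$ and $\Pi^\lambda$ differ by $o(1)$.

Let $I_j=[11bj,\,11b(j+1))$. For each particle that visits $Q$, record the index $j$ of the first interval $I_j$ during which it does so, together with its trajectory on $I_{j-1}\cup I_j\cup I_{j+1}$. By (11), any two visits of a slow particle to $Q$ are less than $11b$ apart in time. Hence, in either system, the records determine the crossing event w.o.p.

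The records form a Poisson process. Up to negligible mass, its intensity at index $j$ is obtained by observing $\nu$ (or $\nu^\lambda$) on $I_{j-1}\cup I_j\cup I_{j+1}$ and keeping the trajectories that visit $Q$ during $I_j$ but not during $I_{j-1}$. Here we have ignored trajectories with an earlier visit, which are not slow. By (9), and again up to negligible mass, the trajectories kept start from a set of at most $C(b/\delta)^2\le Cb^{2.02}$ sites.

For one starting site, the squared Hellinger distance between the laws of the walks of rates $1$ and $1+\lambda$, over a time $33b$, is at most $33b\lambda^2$ (Lemma 9). There are $O(n/b)$ values of $j$. The squared Hellinger distance between the two intensities of records is therefore at most
$$C\,\frac nb\,b^{2.02}\,b\lambda^2+o(1)=O(b^{-0.98})+o(1).$$
By Lemma 9, the laws of the records are $o(1)$ apart in total variation. ∎

*Proof of Claim 4.* Let $n(b)$ be the smallest power of two with $q(b,n(b))\le p_0$. By Claim 3, $b^{1.05}<n(b)\le2b^5$. Let $K\ge20000$ be a constant to be chosen in terms of $p_0$ alone.

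There is $b\ge b_0$ such that $B=Kb\le b_0^2$ and $n(B)\le K^{11}n(b)$. Otherwise, taking the largest $j$ with $K^j\le b_0$, we would get $n(K^jb_0)\ge(b_0/K)^{11}>2b_0^{10}$, which is impossible. Set
$$n=n(B),\qquad\ell=n(b)/2,\qquad b'=B/1000.$$
The first bound in the claim holds by the definition of $n$. For the second, we extend a path that gains so that it starts and ends at multiples of $\ell$, and then apply Claim 2.

For $\zeta\in b'\mathbb Z^2$ with $\|\zeta\|\le B+3b'$, and for an integer $j$ with $|j|\le K^{12}$, a *road* at $(\zeta,j)$ is a path from time $j\ell$ to time $(j+1)\ell$ along which $\|z-\zeta\|\le b'$. To find one, place the crossing event of $Q(b,\ell)$ at time $j\ell$ and at the positions $\zeta-(0,10bl)$, for $1\le l\le K/20000$. Evaluate these events using slow particles only. By (11) they are independent, and each has probability at least $p_0/2$ because $q(b,\ell)>p_0$. So some road is missing with probability at most
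$$CK^{12}(1-p_0/2)^{\lfloor K/20000\rfloor}.$$
Fix $K$ so that this is at most $p_0/3$.

Suppose that all roads exist and that Claim 1 holds at scale $b'$. Let a path in $Q(B,n)$ from $(z^0,t_0)$ to $(z^1,t_1)$ gain $B/50=20b'$. Put $\tau=(b')^{1.05}$. Since $\tau\le2K^2\ell$ and $n\le2K^{11}\ell$, the roads cover all times in $[-\tau,n+\tau]$.

Choose a road that covers time $t_0-\tau$ and lies in $z^0+[b',4b']^2$. Choose another that covers time $t_1+\tau$ and lies in $z^1-[b',4b']^2$. By Claim 1, we can join the first road to the start of our path, and the end of our path to the second road. The resulting path runs between two multiples of $\ell$, stays in $\{\|z\|\le1005b'\}$, and gains at least $12b'$.

There are at most $9K^{24}$ choices for its two end times. Apply Claim 2 to each choice, at scale $b'$, with $R=1010$ and $p=p_0/(27K^{24})$. The gain event has probability at most $2p_0/3+o(1)\le p_0$. The constants were chosen in the order $p_0,K,\eta,\delta_0$. ∎

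*Proof of Theorem 2.* The functions $g_u$ are nondecreasing and uniformly bounded. Iterating Proposition 6 gives $g_u(\delta_0^{2000^j})\le C(1+\eta)^{-j}$ for all $j\ge0$. Hence, with $\beta=\log(1+\eta)/\log2000$,
$$g_u(r)\le C(\log(1/r))^{-\beta}\qquad\text{for }0<r\le3/4.$$
In particular, $\phi$ is differentiable at $0$. The convex function $\mu$ then has derivatives at $u$ in the directions $u$ and $e$, so it is differentiable there. A convex function that is differentiable on an open set has a continuous gradient on that set.

Now let $f\le\mu$ with $f(u)\ge1-\epsilon$. Then $|f(u)-\nabla\mu(u)\cdot u|\le\epsilon$, and
$$\pm rf(e)\le\phi(\pm r)-f(u)\le\epsilon\pm r\phi'(0)+rg_u(r).$$
So $|f(e)-\nabla\mu(u)\cdot e|\le\epsilon/r+g_u(r)$. Taking $r=\sqrt\epsilon$ completes the proof. ∎

## 3 Coexistence using the regularity of the shape

We now restore the sources. Paths continue to use particles of $\Pi$ only.

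If a particle of $\Pi$ first hears a rumor at site $y$ and time $t$, we call $(y,t)$ an *adoption*. Tracing back who informed whom gives a chain of adoptions $(y_1,t_1),\dots,(y_r,t_r)=(y,t)$ of the same rumor, the first of which is caused by a source. We call these the *ancestors* of $(y,t)$. Each of them is joined to $(y,t)$ by a path.

Let $v_1,\dots,v_k$ be unit vectors at equal angles $2\pi/k$, in any orientation, and let $L$ be large. We condition on a motion of the sources during $[0,1]$ with the following property.

**(H)** *For every $i$, source $i$ stays within distance $\sqrt L$ of the segment $[0,Lv_i]$ during $[0,1]$, and is within distance $\sqrt L$ of $Lv_i$ at time $1$.*

This conditioning does not affect $\Pi$. Put $T_0=L^{1/0.97}$ and $T_1=(2T_0)^{1/0.98}$. Since $\kappa<0.97\cdot0.98$, we have
$$T_1^\kappa=o(L)\qquad\text{and}\qquad L=o(T_0).\tag{13}$$

**Lemma 7.** *Under (H), the following statements hold with probability $1-L^{-\omega(1)}$.*

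*(a) Every adoption $(y,t)$ of rumor $j$ satisfies $\mu(y-x)\le t+C\max(t,L)^\kappa$ for some $x\in[0,Lv_j]$.*

*(b) Every adoption $(y,t)$ with $t\ge L$ satisfies $\mu(y-Lv_i)\ge t-Ct^\kappa$ for all $i$.*

*(c) Every particle of $\Pi$ that starts at a site $x$ with $|x|\ge L$ adopts a rumor, and does so within distance $C|x|^{2/3}$ of $x$.*

*(d) Every adoption $(y,t)$ with $t\ge T_0$ has an ancestor $(y^*,t^*)$ with $T_0\le t^*\le T_1$ and*
$$|\nabla\mu(y)-\nabla\mu(y^*)|\le C(\log L)^{-\beta}.$$

*Proof.* We assume that Proposition 5 and Lemma 3, with $m=\sqrt N$, hold for every $N\in\{L,2L,4L,\dots\}$. We also assume that, for each such $N$, every source moves at most $N^{2/3}$ during $[1,N]$. Finally, we assume that every source meets a particle of $\Pi$ during $[1,1+\sqrt L]$, which holds w.o.p. by (KS) and Lemma 3(b). The total failure probability is $L^{-\omega(1)}$. For each $i$, the last assumption gives an occupied point $(x_i',s_i)$ whose particles are informed, with $s_i\le1+\sqrt L$ and $|x_i'-Lv_i|\le2L^{2/3}$.

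For (a), the first ancestor $(y_1,t_1)$ lies on the trajectory of source $j$. So $y_1$ is within distance $C\max(t_1,L)^{2/3}$ of $[0,Lv_j]$. Apply (4) to the path from $(y_1,t_1)$ to $(y,t)$.

For (b), let $w$ be the adopting particle. It is uninformed at time $t-1$, so there is no path from $(x_i',s_i)$ to $(w(t-1),t-1)$. Apply (5) and Lemma 3(a).

For (c), (5) and Lemma 3(a) show that the particle is informed by time $C|x|$. Until then it moves at most $C|x|^{2/3}$.

We turn to (d). By (a) and (b), every adoption with $t\ge T_0$ satisfies
$$|\mu(y)-t|\le Ct^{0.97}.\tag{14}$$
We first check that a chain of ancestors has no long gaps. Since $\mu(y_1)\le CL+Ct_1^{2/3}$, (14) forces $t_1<2T_0$. Next suppose that $t_{i+1}\ge2T_0$. The sites $y_i$ and $y_{i+1}$ are positions of the same slow particle. So (14) and (a) give
$$t_{i+1}-Ct_{i+1}^{0.97}\le\mu(y_{i+1})\le\mu(y_i)+Ct_{i+1}^{2/3}\le t_i+Ct_{i+1}^{0.97},$$
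and therefore $t_i\ge t_{i+1}/2$.

It follows that an adoption $(y,t)$ with $t>T_1$ has an ancestor $(y',t')$ with $T_0\le t^{0.98}/2\le t'\le t^{0.98}$. Let $f=\nabla\mu(y)$, so that $f\le\mu$ and $f(y)=\mu(y)$. By (4) and (14),
$$f(y')\ge\mu(y)-\mu(y-y')\ge t'-Ct^{0.97}\ge(1-Ct^{-0.01})\,\mu(y').$$
Theorem 2, applied at $u=y'/\mu(y')$, now gives
$$|\nabla\mu(y)-\nabla\mu(y')|\le C(\log t)^{-\beta}.$$
Repeat this step until the time lies in $[T_0,T_1]$. Each step multiplies $\log t$ by at most $0.98$. The errors are thus dominated by a geometric series, and their sum is at most $C(\log L)^{-\beta}$. ∎

### 3.1 Proof of Theorem 1

For $x\ne0$, let $\mathbf n(x)=\nabla\mu(x)/|\nabla\mu(x)|$. This is the outer unit normal to $\mathcal S$ at $x/\mu(x)$. Define
$$\mathcal K_i=\{x\ne0:|\mathbf n(x)-v_i|<1/k\}.$$
These cones are open by Theorem 2. They are nonempty because every direction is the outer normal of some supporting line.

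Assume (H) and the conclusions of Lemma 7, with $L$ large in terms of $k$. Consider a particle that starts in $\mathcal K_i$, sufficiently far from the origin. By (c) and (a), it adopts a rumor at a point $(y,t)$ with $t\ge T_0$ and $|\mathbf n(y)-v_i|<3/(2k)$. By (d), it has an ancestor $(y^*,t^*)$ with $T_0\le t^*\le T_1$ and $|\mathbf n(y^*)-v_i|<2/k$.

Suppose that the rumor is $j\ne i$. By (a), (b) and (13), there is $x\in[0,Lv_j]$ such that
$$\mu(y^*-x)-\mu(y^*-Lv_i)\le CT_1^\kappa=o(L).\tag{15}$$
By (13) and (14), $L=o(|y^*|)$. Since $\nabla\mu$ is uniformly continuous on the unit circle, the left side of (15) equals
$$\nabla\mu(y^*)\cdot(Lv_i-x)+o(L).$$
The angle between $\mathbf n(y^*)$ and $v_i$ is at most $2\arcsin(1/k)\le2\pi/(3k)$. Its angle with $v_j$ is then at least $4\pi/(3k)$. Hence
$$\mathbf n(y^*)\cdot(Lv_i-x)\ge L\Big(\cos\frac{2\pi}{3k}-\max\Big\{0,\cos\frac{4\pi}{3k}\Big\}\Big).$$
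The bracket is positive, and $|\nabla\mu|$ is bounded away from zero. This contradicts (15) for large $L$. So, under (H), with probability $1-L^{-\omega(1)}$, for every $i$ all but finitely many particles that start in $\mathcal K_i$ adopt rumor $i$. The estimate is uniform in the orientation of $v_1,\dots,v_k$.

Given $x_1,\dots,x_k$, choose $L$ so large that this probability is positive and $|x_i|\le\sqrt L/2$ for all $i$. Then (H) has positive probability, since a source can follow any prescribed finite lattice path during $[0,1]$. This proves the first assertion.

For $k=2$, move the origin to a site nearest to the midpoint of $x_1$ and $x_2$. Take $L=|x_1-x_2|/2$ and $v_1=-v_2=(x_1-x_2)/|x_1-x_2|$. Then (H) holds whenever each source moves less than $\sqrt L/2$ during $[0,1]$. This has probability $1-L^{-\omega(1)}$, which proves the second assertion. ∎

## 4 Conclusion

We have shown that any number of rumors can coexist among random walk particles on $\mathbb Z^2$, at every density and under every rule for breaking ties. The proof combines a polynomial rate in the shape theorem with a logarithmic modulus for the normal of the shape. It needs neither curvature nor strict convexity.

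We have not settled the problem in dimensions $d\ge3$. There, a box that follows an edge of the limit shape is unbounded in the remaining directions, and the change of measure in Claim 3 no longer applies. It would also be interesting to adapt the planar argument to the multitype contact process, where sites change type behind the front.

## A Standard probabilistic estimates

**Lemma 8 (Azuma's inequality with exceptions).** *Let $M_0,\dots,M_J$ be a martingale with $|M_j|\le H$. Suppose that each increment exceeds $a$ in absolute value with probability at most $\epsilon$. Then, for $x>0$,*
$$\mathbb P[|M_J-M_0|>x+1]\le2\exp\{-x^2/(8Ja^2)\}+(1+2H)J\epsilon.$$

*Proof.* Replace by zero each increment that exceeds $a$ in absolute value. This changes the sum with probability at most $J\epsilon$. The absolute conditional means of the new increments have a sum of expectation at most $2HJ\epsilon$. Apply Markov's inequality to that sum, and Azuma's inequality to the centered increments. ∎

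For finite measures, write $d_H(\nu_1,\nu_2)^2=\int(\sqrt{d\nu_1}-\sqrt{d\nu_2})^2$ for the squared Hellinger distance.

**Lemma 9 (Comparison of Poisson processes).** *Let $P_1,P_2$ be the laws of Poisson processes with finite intensities $\nu_1,\nu_2$. Then both $d_H(P_1,P_2)$ and the total variation distance between $P_1$ and $P_2$ are at most $d_H(\nu_1,\nu_2)$.*

*Proof.* Summing over the number of points gives $\int\sqrt{dP_1\,dP_2}=\exp\{-d_H(\nu_1,\nu_2)^2/2\}$. Call this number $A$. Then $d_H(P_1,P_2)^2=2(1-A)$, and the total variation distance is at most $\sqrt{1-A^2}$. ∎

**Lemma 10 (van den Berg–Kesten inequality for Poisson processes [2]).** *Let $E_1,\dots,E_r$ be increasing events for $\Pi$. The probability that $\Pi$ contains pairwise disjoint finite sets $\Pi_1,\dots,\Pi_r$, with $E_i$ holding for $\Pi_i$ for every $i$, is at most $\prod_i\mathbb P[E_i]$.*

The inequality for marked Poisson processes in a bounded region applies to the particles that start in a finite box, with their trajectories as marks. Letting the box increase to $\mathbb Z^2$ gives the form above.

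## References

[1] K. S. Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. *Ann. Probab.* 25 (1997), 30–55.

[2] J. van den Berg. A note on disjoint-occurrence inequalities for marked Poisson point processes. *J. Appl. Probab.* 33 (1996), 420–426.

[3] D. Blackwell. An analog of the minimax theorem for vector payoffs. *Pacific J. Math.* 6 (1956), 1–8.

[4] M. Deijfen, T. Hirscher and F. Lopes. Competing frogs on $\mathbb Z^d$. *Electron. J. Probab.* 24 (2019).

[5] O. Garet and R. Marchand. Coexistence in two-type first-passage percolation models. *Ann. Appl. Probab.* 15 (2005), 298–330.

[6] O. Häggström and R. Pemantle. First passage percolation and a model for competing spatial growth. *J. Appl. Probab.* 35 (1998), 683–692.

[7] M. Heydenreich, C. Hirsch and D. Valesin. Uniformity of hitting times of the contact process. arXiv:1705.00101.

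[8] C. Hoffman. Coexistence for Richardson type competing spatial growth models. *Ann. Appl. Probab.* 15 (2005), 739–747.

[9] H. Kesten. On the speed of convergence in first-passage percolation. *Ann. Appl. Probab.* 3 (1993), 296–338.

[10] H. Kesten and V. Sidoravicius. The spread of a rumor or infection in a moving population. *Ann. Probab.* 33 (2005), 2402–2462.

[11] H. Kesten and V. Sidoravicius. A shape theorem for the spread of an infection. *Ann. of Math.* 167 (2008), 701–766.

[12] G. Last and M. Penrose. *Lectures on the Poisson Process.* Cambridge University Press, 2017.

[13] C. M. Newman. A surface view of first-passage percolation. In *Proceedings of the International Congress of Mathematicians (Zürich, 1994)*, Birkhäuser, 1995, 1017–1023.

[14] OpenAI. Strict convexity and differentiability of the planar exponential first-passage limit shape. Preprint, September 2026, github.com/openai/math.
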